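\documentclass[12pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb}

\newtheorem{itheo}{Theorem}
\renewcommand{\theitheo}{\Alph{itheo}}
\newtheorem*{conj}{Conjecture}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\let\phi\varphi
\let\epsilon\varepsilon
\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\C{\mathbf{C}}
\def\A{\mathbf{A}}
\def\PP{\mathbf{P}}
\def\Fp{\mathbf{F}_p}
\def\Fpbar{\overline{\mathbf{F}}_p}
\def\Cp{\mathbf{C}_p}
\def\Qbar{\overline{\mathbf{Q}}}
\def\OO{\mathcal{O}}
\def\J{\mathcal{J}}
\def\cS{\mathcal{S}}
\def\cY{\mathcal{Y}}
\def\hh{\widehat{h}}
\def\Fr{\mathrm{Fr}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Spec}{Spec}
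\DeclareMathOperator{\dv}{div}

\title[Lifts of Frobenius and relative Manin--Mumford]{Lifts of Frobenius and the relative dynamical Manin--Mumford conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of DeMarco and Mavraki on preperiodic points in families of endomorphisms of $\PP^N$, and its Bogomolov form, for every marked family whose rank is attained modulo $p$ by its members that lift Frobenius. The integer $N$ and the dimension of the base are arbitrary, and the family may be degenerate. The proof uses a height inequality for degenerate families, which holds with no assumption on the reduction.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $q \geq 2$ be an integer. A \emph{marked family} $(S,f,a)$, over an algebraically closed field of characteristic zero, consists of an irreducible quasi-projective variety $S$, an algebraic family $(f_s)_{s \in S}$ of endomorphisms of $\PP^N$ of degree $q$, and a morphism $a : S \to \PP^N$. We write $d = \dim S$ and $a_n(s) = f_s^n(a(s))$. A parameter $s$ is \emph{preperiodic} if $a(s)$ is preperiodic for $f_s$. One would like to know when the preperiodic parameters are Zariski dense in $S$. Three integers are relevant.

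\begin{itemize}
\item The \emph{rank} $\nu$ is the largest $j \leq d$ such that $q^{-nj}\bigl((a_n^*\OO(1))^j \cdot H^{d-j}\bigr)$ does not tend to $0$. Here $H$ is a nef and big divisor on a projective model of $S$, and the product is computed on a model to which $a_n$ extends. Over $\C$, this is the largest $j$ such that the $j$-th power of the Green current is nonzero on the graph of $a$, by \cite[Thm.~1.2]{Guo}. The family is \emph{degenerate} if $\nu < d$.
\item The \emph{orbit dimension} $\rho$ is the dimension of the Zariski closure of $\{a_n : n \geq 0\}$ in $\PP^N$ over the function field of $S$.
\item The \emph{special dimension} $r$ is the least dimension of a special subvariety of the generic fibre containing $a$. Special means preperiodic for some polarizable endomorphism of an $f$-periodic subvariety which commutes with an iterate of $f$.
\end{itemize}

We have $\nu \leq r \leq \rho$. The first inequality is \cite[Prop.~2.2]{DM}. The second holds because $a$ lies on an iterated preimage of a $\rho$-dimensional component of its orbit closure, and such a component is preperiodic. DeMarco and Mavraki \cite[Conj.~1.1 and 2.3]{DM} proposed the following relative form of the dynamical Manin--Mumford conjecture.

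\begin{conj}
The preperiodic parameters of a marked family are Zariski dense if and only if $r = \nu$.
\end{conj}

They proved that $r=\nu$ implies density \cite[Thm.~1.5]{DM}. Over $\Qbar$, let $\hh(s)$ be the canonical height of $a(s)$ for $f_s$. For a real function $\eta$ on $S(\Qbar)$, let $\mu_S(\eta)$ be its essential minimum, that is, the infimum of the $c$ such that $\{\eta \leq c\}$ is Zariski dense. The Bogomolov form of the conjecture \cite[Rem.~1.4]{DM} says that $\mu_S(\hh) = 0$ already implies $r = \nu$.

The conjecture is known for $N=1$ \cite{DeM}, and for abelian schemes by the theorem of Gao and Habegger \cite{GH}, which followed work of Masser and Zannier \cite{MZ}. For split maps of $(\PP^1)^k$, after \cite{GNY}, \cite{MS} and \cite{GY} among others, it is the subject of \cite[Thm.~1.4]{DAO}. Much less is known for maps which are not split and do not come from a group. There are results for a single polynomial map of the plane \cite{DFR}, for families of polynomial skew products \cite{NZ}, and for maps varying in the full parameter space \cite{GT}.

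Suppose that $q$ is a power of a prime $p$. An endomorphism of $\PP^N$ over a valued field of residue characteristic $p$ is a \emph{lift of Frobenius} if it can be written with integral coefficients so that its reduction is $\Fr = (X_0^q,\dots,X_N^q)$. The result closest to ours is due to Xie \cite[Thm.~1.1]{Xie}, who extended a theorem of Medvedev and Scanlon \cite{MeS}: for a single lift of Frobenius over $\Cp$, a subvariety in which periodic points are dense is periodic.

In this paper we let the map vary, and we allow preperiodic points and small points. Fix an embedding $\Qbar \subset \Cp$. For a marked family over $\Cp$, put
$$\Sigma = \bigl\{\overline{a(s)} : s \in S(\Cp),\ f_s \text{ is a lift of Frobenius}\bigr\} \subset \PP^N(\Fpbar),$$
where the bar denotes reduction. This set is Zariski closed (lemma \ref{lemm lift}). Let $e$ be its dimension, with $e = -\infty$ if it is empty.

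\begin{itheo}
\label{theo main}
Let $(S,f,a)$ be a marked family over $\Cp$ such that $e \geq \nu$. The following are equivalent:
\begin{enumerate}
\item the preperiodic parameters are Zariski dense in $S$;
\item $r = \nu$;
\item $\rho = \nu$.
\end{enumerate}
If the family is defined over $\Qbar$, these conditions are also equivalent to
\begin{enumerate}
\item[(4)] $\mu_S(\hh) = 0$.
\end{enumerate}
\end{itheo}

Conditions (1) and (4) involve all parameters, not only those at which $f_s$ lifts Frobenius. The hypothesis holds whenever $e = d$, which can be read off from the equations modulo $p$. It is a real restriction, and we do not prove the conjecture when $e<\nu$. In the following two cases, however, no assumption on $e$ is needed. The first is a Masser--Zannier theorem for periodic points of lifts of Frobenius.

\begin{itheo}
\label{theo curves}
Let $(S,f,a)$ be a marked family over $\Cp$, where $S$ is a curve. Suppose that for infinitely many $s$, the map $f_s$ is a lift of Frobenius and $a(s)$ is periodic. Then $\rho \leq 1$.
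\end{itheo}

The second concerns the analogues in dimension $N$ of the family $z^2+c$. When $N=2$ and $g = (x_1^q,x_2^q)$, the curves that occur were classified in \cite{GKNY}.

\begin{itheo}
\label{theo mandel}
Let $g : \A^N \to \A^N$ be a polynomial map of degree $q$ with coefficients in $\OO_{\Cp}$ whose reduction is $(x_1^q,\dots,x_N^q)$. Let $V \subset \A^N$ be any irreducible closed subvariety. The $c \in V$ such that $0$ is preperiodic for $g+c$ are Zariski dense in $V$ if and only if the family $(V,g+c,0)$ has orbit dimension $\dim V$.
\end{itheo}

The proof of theorem \ref{theo main} follows the strategy of Ullmo and Zhang \cite{Ull,Zha98}, which is to contradict equidistribution on an auxiliary variety. As in \cite{Gub}, we do so at a finite place. Our auxiliary variety is the closure of the orbit of the graph of $a$. Under a lift of Frobenius, the orbit of a point stays modulo $p$ on every subvariety defined over $\Fp$ that contains this point. If $\rho > \nu$, this is incompatible with the equidistribution theorem of Yuan and Zhang \cite{YZ}.

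That theorem does not apply to degenerate families. To treat them we prove the following inequality, in which $q$ is arbitrary and $h$ is the Weil height.

\begin{itheo}
\label{theo degenerate}
Let $(S,f,a)$ be any marked family over $\Qbar$, and let $u_1,\dots,u_d$ be algebraically independent rational functions on $S$. There is a set $I \subset \{1,\dots,d\}$ with $d-\nu$ elements such that
$$\mu_S\Bigl(\hh + \sum_{i \in I} h \circ u_i\Bigr) \leq (d+1)\,\mu_S(\hh).$$
\end{itheo}

\subsection*{Organization of the paper}
Section 1 sets up heights and intersection numbers. Section 2 proves a geometric inequality, which is used in section 3 to prove theorem \ref{theo degenerate}. Section 4 contains the properties of lifts of Frobenius that we need. In section 5 we reduce theorem \ref{theo main} to a statement over $\Qbar$, which is proved in section 6. Theorems \ref{theo curves} and \ref{theo mandel} are deduced in section 7.

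\section{Heights and intersection numbers}
\label{sec heights}

Let $(S,f,a)$ be a marked family over $\Qbar$ and let $(u_i)$ be a finite family of regular functions on $S$. Every point of $S$ has an affine neighbourhood on which $f$ lifts to a family $F$ of homogeneous maps of $\A^{N+1}$ and $a$ lifts to a morphism $\mathbf{a} : S \to \A^{N+1}\setminus\{0\}$. In this section we replace $S$ by such a neighbourhood, closed in some $\A^{N'}$, and we put $\mathbf{a}_n = F^n(\mathbf{a})$.

Let $K$ be a number field of definition. For a place $v$ of $K$, let $\|\cdot\|_v$ be the maximum norm and let $\kappa_v = [K_v:\Q_v]/[K:\Q]$. By the Nullstellensatz, a power of each $X_i$ lies in the ideal of $K[S][X_0,\dots,X_N]$ generated by the coordinates of $F$. Hence there are an integer $C \geq 1$ and constants $C_v \geq 0$, almost all zero, such that $\lambda_v(s) = C\log^+\|s\|_v + C_v$ satisfies
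$$\bigl|\log\|F_s(x)\|_v - q\log\|x\|_v\bigr| \leq \tfrac12\lambda_v(s), \qquad \sum_i \log^+|u_i(s)|_v \leq \lambda_v(s)$$
for all $s \in S(\C_v)$ and $x \neq 0$. Put
$$g_{n,v} = q^{-n}\bigl(\log\|\mathbf{a}_n\|_v + \lambda_v\bigr), \qquad \epsilon_n = \tfrac12 q^{-n-1}.$$
We have $g_{n+1,v} \leq q^{-n}\log\|\mathbf{a}_n\|_v + \frac32 q^{-n-1}\lambda_v \leq g_{n,v} - \epsilon_n\lambda_v$, and therefore
\begin{equation}
\label{eq decreasing}
g_{n',v} + \epsilon_n\sum_i \log^+|u_i|_v \leq g_{n,v} \qquad (n' > n).
\end{equation}

The $g_{n,v}$ are Green functions for a $\Q$-divisor $M_n$, supported outside $S$, on the closure of the graph of $a_n$ in $\PP^{N'} \times \PP^N$. Its class is $q^{-n}(a_n^*\OO(1) + H)$, where $H$ is $C$ times the hyperplane at infinity of $\PP^{N'}$. We write $\overline{M}_n$ for the resulting adelic $\Q$-line bundle and $h_n$ for its height function. On $S(\Qbar)$, the functions $h_n$ decrease to $\hh$. By \eqref{eq decreasing} at an archimedean place, $M_n - M_{n+1}$ is effective on a common normal model.

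We often use the fact that a product of nef divisors does not decrease when one factor is replaced by a larger nef divisor. In particular, $\nu$ does not depend on the nef and big divisor used to define it.

\begin{lemm}
\label{lemm limit}
Let $\Lambda$ be a product of $d-j$ nef divisors on a projective model of $S$. The sequences $(M_n^j \cdot \Lambda)$ and $q^{-nj}((a_n^*\OO(1))^j \cdot \Lambda)$ have a common limit $(L^j \cdot \Lambda)$. This limit is zero if $j > \nu$. It is positive if $j=\nu$ and the factors of $\Lambda$ are big.
\end{lemm}
\begin{proof}
The first sequence is nonnegative and decreasing, and it differs from the second by at most $jq^{-n}(M_0^{j-1} \cdot H \cdot \Lambda)$. The last two assertions hold because any divisor is dominated, up to linear equivalence, by a multiple of any big divisor.
\end{proof}

Let $\overline{H}_i$ be the pullback by $u_i$ of $\OO_{\PP^1}(1)$ with its Weil metrics. For a set $I$ of indices, put $\overline{H}_I = \sum_{i \in I}\overline{H}_i$ and $h_I = \sum_{i \in I} h \circ u_i$. The bundles $\overline{M}_n$ and $\overline{H}_i$ are nef, so their arithmetic intersection numbers are nonnegative. A product in which some $\overline{H}_i$ occurs twice is zero, by the projection formula and because $\PP^1$ has Weil height zero.

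We divide arithmetic intersection numbers by $[K:\Q]$. The next statement combines the arithmetic Hilbert--Samuel formula, Minkowski's theorem and the theorem of successive minima; see \cite[Thm.~1.7 and 1.10]{Zha95}.

\begin{theo}[Zhang]
\label{theo zhang}
Let $\overline{A}$ be an ample $\Q$-line bundle with a semipositive adelic metric on a projective variety $X$ of dimension $d$ over $K$. Assume that $h_{\overline{A}} \geq 0$ on $X(\Qbar)$.
\begin{enumerate}
\item We have $(\overline{A}^{d+1}) \geq \mu_X(h_{\overline{A}})\,(A^d)$.
\item If $(\overline{A}^{d+1}) > (d+1)c\,(A^d)$, then some multiple $mA$ has a nonzero section whose norm is at most $1$ at the finite places and at most $\exp(-cm)$ at the archimedean places.
\end{enumerate}
\end{theo}

\section{A self-intersection inequality}

The result of this section is an algebraic variant of Demailly's self-intersection inequality \cite{Dem}. We use asymptotic multiplier ideals in the same way as \cite{ELMNP}. Some care is needed because the variety may be singular and the constant must not depend on the compactification.

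Let $S$ be a normal affine variety of dimension $d$ over $\Qbar$. A \emph{graded family} is a sequence $R = (R_m)_{m \geq 1}$ of sets of nonzero regular functions on $S$, not all empty, such that $R_mR_{m'} \subset R_{m+m'}$. For a divisorial valuation $\val$ with a centre on $S$, we put
$$\val(R) = \inf\{\val(\phi)/m : m \geq 1,\ \phi \in R_m\}.$$

\begin{prop}
\label{prop selfint}
Let $\val_0$ be a divisorial valuation whose centre $P \subset S$ has codimension $j \geq 1$, and let $\delta > 0$. There exists $\sigma > 0$, depending only on $S$, $\val_0$ and $\delta$, with the following property.

Let $X$ be a normal projective compactification of $S$ and let $A$ be a nef $\Q$-Cartier divisor on $X$ supported outside $S$. Let $R$ be a graded family with $\dv(\phi) + mA \geq 0$ for all $\phi \in R_m$. Assume that $\val_0(R) \geq \delta$, and that $\val(R) = 0$ for every divisorial valuation whose centre strictly contains $P$. Then, for every product $\Lambda$ of $d-j$ nef divisors on $X$,
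$$(A^j \cdot \Lambda) \geq \sigma^j (\Lambda \cdot \overline{P}).$$
\end{prop}
\begin{proof}
Let $U = \Spec \OO_{S,P}$. Fix a projective resolution $\widetilde{S} \to S$ on which the ideal of $P$ becomes an invertible ideal $\OO(-E)$. The ring $\OO_{S,P}$ is normal and excellent, so any two divisorial valuations centred at its maximal ideal are bounded on it by multiples of each other (Izumi's theorem, see \cite[Thm.~1.2]{HS}). We can thus choose a rational number $\sigma > 0$ such that $\val_0(R) \geq \delta$ implies
\begin{equation}
\label{eq izumi}
\ord_{E'}(R) \geq \sigma\ord_{E'}(E)
\end{equation}
for each component $E'$ of $E$ which dominates $P$.

Extend $\widetilde{S} \to S$ to a resolution $\widetilde{X} \to X$. Choose a very ample divisor $A_0$ such that $A_1 = K_{\widetilde{X}} + (d+1)A_0$ is ample. When $mA$ is Cartier, let $\mathfrak{a}_m$ be the base ideal of $R_m \subset H^0(\widetilde{X},mA)$. Let $\ell \geq 1$ be such that $\ell A$ is Cartier and $\ell\sigma \in \Z$. Let $\J$ be the largest of the multiplier ideals $\J(\mathfrak{a}_m^{\ell/m})$, and put $D = \ell A + A_1$. The standard properties of multiplier ideals \cite[\S9.4, \S9.5, \S11.1]{Laz} give the following.
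\begin{itemize}
\item The sheaf $\J \otimes \OO(D)$ is globally generated, by Nadel vanishing.
\item Each component $Z$ of the zero set of $\J$ satisfies $\ord_Z(R) \geq 1/\ell$. By our assumption, the part of this zero set lying over $U$ is contained in the closed fibre.
\item For each prime divisor $E'$, we have $\ord_{E'}(\J) \geq \lfloor \ell\ord_{E'}(R)\rfloor$. By \eqref{eq izumi}, it follows that $\J \subset \OO(-\ell\sigma E)$ over $U$.
\end{itemize}
Let $X' \to \widetilde{X}$ be a resolution on which $\J$ becomes $\OO(-\Gamma)$. Then $B = D - \Gamma$ is nef. Over $U$, the divisor $\Gamma - \ell\sigma E$ is effective and supported in the closed fibre.

Consider $j$ divisors on $X' \times_X U$, one of which is supported in the closed fibre. We write $\langle D_1 \cdots D_j\rangle$ for the degree of their product over the residue field of $U$. This number is symmetric and multilinear. It is nonnegative if one factor is effective and supported in the closed fibre and the others are nef on that fibre. The divisors $B$, $D$, $-E$ and $B' = D - \ell\sigma E$ are nef on the closed fibre. For $0 \leq i \leq j-2$ we get
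$$\langle E \cdot B^{i+1}B'^{\,j-2-i}\rangle - \langle E \cdot B^{i}B'^{\,j-1-i}\rangle = \langle (\Gamma - \ell\sigma E) \cdot (-E) \cdot B^iB'^{\,j-2-i}\rangle \geq 0.$$
Consequently
$$\langle \Gamma \cdot B^{j-1}\rangle \geq \ell\sigma\langle E \cdot B^{j-1}\rangle \geq \ell\sigma\langle E \cdot B'^{\,j-1}\rangle \geq (\ell\sigma)^j\langle E \cdot (-E)^{j-1}\rangle \geq (\ell\sigma)^j,$$
the last bracket being the multiplicity of $\OO_{S,P}$.

We now compute on $X'$. Discarding the components of $\Gamma$ whose image is not $\overline{P}$, and applying the projection formula to the others, we obtain
$$(D^j \cdot \Lambda) \geq (D \cdot B^{j-1} \cdot \Lambda) \geq (\Gamma \cdot B^{j-1} \cdot \Lambda) \geq \langle \Gamma \cdot B^{j-1}\rangle(\Lambda \cdot \overline{P}) \geq (\ell\sigma)^j(\Lambda \cdot \overline{P}).$$
It remains to divide by $\ell^j$ and to let $\ell$ tend to infinity.
\end{proof}

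\section{Small points on degenerate families}

We prove a pointwise form of theorem \ref{theo degenerate}.

\begin{prop}
\label{prop pointwise}
Let $(S,f,a)$ be a marked family over $\Qbar$, and let $(u_i)$ be regular functions defining a quasi-finite map from $S$ to an affine space. For every $y \in S(\Qbar)$, there are an irreducible closed subvariety $P \ni y$ and a set $I$ of $d-\nu$ indices such that
$$\mu_P(\hh + h_I) \leq (d+1)\hh(y).$$
\end{prop}
\begin{proof}
We argue by induction on $d$. Put $k = d-\nu$. If $k=0$, take $P = \{y\}$. Assume that $k \geq 1$. Passing to the normalization of a neighbourhood of $y$, we may assume that $S$ is normal and as in section \ref{sec heights}. Choose a point $\widetilde{y}$ above $y$ on a resolution of $S$, and enlarge $K$ so that both are defined over $K$.

The divisor $\sum_i H_i$ is nef and big, and $H_i^2 = 0$. By lemma \ref{lemm limit}, there is a set $I$ of $k$ indices with $(L^\nu \cdot \prod_{i \in I}H_i) > 0$. Let $\mu = \mu_S(\hh + h_I)$. If $\mu \leq (d+1)\hh(y)$, take $P = S$. Otherwise choose $c$ such that
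$$\hh(y) < c < \mu/(d+1).$$
We will find an irreducible $P \subsetneq S$ through $y$ on which the family has rank $\nu(P) \leq \dim P - k$. The induction hypothesis applied to $P$ then finishes the proof, since removing indices from a set $I$ only decreases $h_I$.

Put $\chi_v = 1$ if $v$ is archimedean and $\chi_v = 0$ otherwise. Let $R^n_m$ be the set of nonzero $\phi \in K[S]$ such that
$$\log|\phi|_v \leq m(g_{n,v} - c\chi_v) \quad \text{on } S(\C_v), \text{ for all } v.$$
We have $R^n_mR^n_{m'} \subset R^n_{m+m'}$ and $R^{n+1}_m \subset R^n_m$. The archimedean bound shows that $\dv(\phi) + mM_n \geq 0$ on a normal model, for $\phi \in R^n_m$.

\emph{Step 1: for every $n$, some $R^n_m$ is nonempty.} Let $\epsilon = \epsilon_n$ and $n' > n$. We work on the closure of $S$ in $\PP^{N'} \times \PP^N \times (\PP^1)^I$, embedded by means of $a_{n'}$ and the $u_i$. There $M_{n'} + H_I$ and $M_{n'} + \epsilon H_I$ are ample. In the expansion of $(\overline{M}_{n'} + \epsilon\overline{H}_I)^{d+1}$, all terms are nonnegative, and those containing more than $k$ factors $\overline{H}_i$ vanish. Since $h_{n'} \geq \hh$ on $S$, theorem \ref{theo zhang}(1) gives
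$$(\overline{M}_{n'} + \epsilon\overline{H}_I)^{d+1} \geq \epsilon^k(\overline{M}_{n'} + \overline{H}_I)^{d+1} \geq \epsilon^k\mu\,(M_{n'} + H_I)^d.$$
On the other hand, lemma \ref{lemm limit} shows that for every $\tau > 0$,
$$\lim_{n' \to \infty}(M_{n'} + \tau H_I)^d = \tau^k\,\frac{d!}{\nu!}\Bigl(L^\nu \cdot \prod_{i \in I}H_i\Bigr) > 0.$$
Comparing $\tau = 1$ with $\tau = \epsilon$, we find that for $n'$ large enough
$$(\overline{M}_{n'} + \epsilon\overline{H}_I)^{d+1} > (d+1)c\,(M_{n'} + \epsilon H_I)^d.$$
The section given by theorem \ref{theo zhang}(2) belongs to $R^n_m$, by \eqref{eq decreasing}. Thus each $R^n$ is a graded family.

\emph{Step 2: $\ord_{\widetilde{y}}(R^n) > 0$ for $n$ large enough.} Fix $n$ with $h_n(y) < c$. Expand the coordinates of $s$ and of $\mathbf{a}_n$ in local parameters at $\widetilde{y}$. By Eisenstein's theorem, these series converge near $0$ at every place and have integral coefficients at almost all places. We can therefore choose radii $r_v \in (0,1]$ and numbers $\eta_v \geq 0$, with $r_v = 1$ and $\eta_v = 0$ for almost all $v$, such that $g_{n,v} \leq g_{n,v}(y) + \eta_v$ on the open polydisc of radius $r_v$, and such that
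$$c' := c - h_n(y) - \sum_v\kappa_v\eta_v > 0.$$
Let $\phi \in R^n_m$, and let $\gamma \in K^\times$ be a nonzero Taylor coefficient of $\phi$ of degree $\ord_{\widetilde{y}}(\phi)$. Cauchy's inequality gives
$$\log|\gamma|_v \leq m\bigl(g_{n,v}(y) + \eta_v - c\chi_v\bigr) + \ord_{\widetilde{y}}(\phi)\log(1/r_v).$$
By the product formula, $\ord_{\widetilde{y}}(\phi)\sum_v\kappa_v\log(1/r_v) \geq c'm$, which proves the claim.

\emph{Step 3: the subvariety $P$.} Consider the centres on $S$ of the divisorial valuations $\val$ such that $\val(R^n) > 0$ for some $n$. By step 2, $\{y\}$ is one of them. Let $P$ be maximal among those containing $y$, and let $j \geq 1$ be its codimension. Choose $\val_0$ with centre $P$ and $n_0$ such that $\delta = \val_0(R^{n_0}) > 0$.

For $n \geq n_0$ we have $\val_0(R^n) \geq \delta$. By maximality of $P$, proposition \ref{prop selfint} applies to $R^n$ and $A = M_n$, with a constant $\sigma$ independent of $n$. With $i = \nu(P)$, it gives
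$$(M_n^{i+j} \cdot H^{d-i-j}) \geq \sigma^j(M_n^i \cdot H^{d-i-j} \cdot \overline{P}).$$
By lemma \ref{lemm limit} applied to $P$, the right-hand side has a positive limit. Hence $\nu \geq \nu(P) + j$, that is, $\nu(P) \leq \dim P - k$.
\end{proof}

\begin{proof}[Proof of theorem \ref{theo degenerate}]
Shrink $S$ so that $u$ is a quasi-finite morphism. Let $c > \mu_S(\hh)$. There is one set $I$ which works in proposition \ref{prop pointwise} for a Zariski dense set of points $y$ with $\hh(y) < c$. Each of these points lies in the closure of $\{\hh + h_I \leq (d+1)c\}$, so that $\mu_S(\hh + h_I) \leq (d+1)c$. Since there are finitely many sets $I$, we may let $c$ tend to $\mu_S(\hh)$.
\end{proof}

\section{Lifts of Frobenius}

From now on, $q$ is a power of $p$. Let $f$ be an endomorphism of degree $q$ of $\PP^N$ over a valued field of residue characteristic $p$. Normalize its lift $F = (F_0,\dots,F_N)$ so that $X_0^q$ has coefficient $1$ in $F_0$. Let $\Delta(f)$ be the largest absolute value of a coefficient of $F - \Fr$, with $\Delta(f) = +\infty$ if this normalization is impossible. Thus $f$ is a lift of Frobenius if and only if $\Delta(f) < 1$. For a form $G \in \Z[X_0,\dots,X_N]$ and $x \in \PP^N$, we write $\|G(x)\|$ for the absolute value of $G$ at a lift of $x$ of norm $1$.

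\begin{lemm}
\label{lemm trap}
Let $|p| < \theta < 1$. If $\Delta(f) < \theta$ and $\|G(x)\| < \theta$, then $\|G(f^n(x))\| < \theta$ for all $n \geq 0$.
\end{lemm}
\begin{proof}
The map $F$ preserves the vectors of norm $1$, and $G \circ \Fr \equiv G^q \bmod p$. Hence $\|G(f(x))\| \leq \max(\|G(x)\|^q,|p|,\Delta(f))$.
\end{proof}

\begin{lemm}
\label{lemm lift}
Let $(S,f,a)$ be a marked family over $\Cp$. The set $\Sigma$ is Zariski closed, and it does not change when $S$ is replaced by a dense open subset. Let $\Omega$ be an algebraically closed valued extension of $\Cp$, with residue field $k_\Omega$. Then $\Sigma(k_\Omega)$ is the set of the points $\overline{a(s)}$, for $s \in S(\Omega)$ such that $\Delta(f_s) < 1$.
\end{lemm}
\begin{proof}
View $f$ as a map from $S$ to the projective space $\PP'$ of coefficients. Let $\mathfrak{Z}$ be the closure of the image of $(f,a)$ in $\PP' \times \PP^N$ over $\OO_{\Cp}$. It is flat, with irreducible generic fibre. Every point of $\mathfrak{Z}(k_\Omega)$ is therefore the reduction of a Zariski dense set of points of $\mathfrak{Z}(\Omega)$ \cite[\S4.2]{OP}, and in particular of a point coming from $S(\Omega)$. It follows that $\Sigma$ is the fibre of $\mathfrak{Z}_{\Fpbar}$ over the point $\Fr$ of $\PP'$, which gives all the assertions.
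\end{proof}

We now recall the equidistribution theorem. Let $Y$ be a geometrically integral quasi-projective variety of dimension $D$ over a number field $K$, and let $v$ be a place above $p$. Suppose given finitely many marked families of degree $q$ with base $Y$. Let $b : Y \to \PP = \prod_i\PP^{N_i}$ be the product of the marked points, $b_n$ its $n$-th iterate, and $\hh_b$ the sum of the canonical heights. Give $\OO_{\PP}(1,\dots,1)$ its standard metric. Let $\mathfrak{m}_n$ be $q^{-nD}$ times the Chambert-Loir measure \cite{CL} of its pullback by $b_n$, on the Berkovich space $Y_v^{\mathrm{an}}$.

\begin{theo}[{Yuan--Zhang \cite[\S3.6 and Thm.~6.2.3]{YZ}}]
\label{theo equi}
The measures $\mathfrak{m}_n$ converge to a measure $\mathfrak{m}$ against compactly supported continuous functions, and their total masses converge to a number $\mathrm{vol}$. Assume that $\mathrm{vol} > 0$. If $(y_i)$ is a generic sequence in $Y(\Qbar)$ with $\hh_b(y_i) \to 0$, then the Galois orbits of the $y_i$ over $K$ equidistribute to $\mathfrak{m}/\mathrm{vol}$.
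\end{theo}

Here a sequence is generic if each proper closed subset contains only finitely many of its terms. The \emph{transcendence degree} of a point in characteristic $p$ will mean that of the field it generates over $\Fp$.

\begin{prop}
\label{prop atom}
Let $\eta$ be an absolute value of $K(Y)$ extending $v$. Suppose that at $\eta$ all the maps are lifts of Frobenius and the reduction $\overline{b}$ has transcendence degree $D$. If $(y_i)$ is generic and $\hh_b(y_i) \to 0$, then every neighbourhood of $\eta$ in $Y_v^{\mathrm{an}}$ contains a conjugate over $K$ of some $y_i$.
\end{prop}
\begin{proof}
Let $k_v$ be the residue field of $v$. Let $\mathfrak{X}$ be a normal projective model over $\OO_{K_v}$ of a compactification of $Y$, such that $b_n$ extends to $\mathfrak{X}$. Let $W$ be the centre of $\eta$ on $\mathfrak{X}$. The reduction of $b_n$ at $\eta$ is $\Fr^n(\overline{b})$, which has transcendence degree $D$. Hence $W$ is a component of the special fibre, $\eta$ is the point attached to it, and $k_v(W)$ is the residue field of $\eta$. By the definition of the Chambert-Loir measure,
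$$q^{nD}\mathfrak{m}_n(\{\eta\}) \geq \deg_{b_n^*\OO(1,\dots,1)}(W) \geq [k_v(\overline{b}) : k_v(\overline{b})^{q^n}] = q^{nD}.$$
Thus $\mathrm{vol} \geq 1$, and $\int\chi\,d\mathfrak{m} \geq \chi(\eta)$ for every compactly supported continuous function $\chi \geq 0$. We conclude by theorem \ref{theo equi}.
\end{proof}

\section{Descent to the algebraic numbers}

We now add auxiliary functions to the family. They remove both its degeneracy and the transcendental numbers among its coefficients.

\begin{prop}
\label{prop descent}
Let $(S,f,a)$ be a marked family over $\Cp$, of rank $\nu \leq e$ and orbit dimension $\rho$, which satisfies condition (1) or (4) of theorem \ref{theo main}. There exist a marked family $(\cS,f,a)$ over $\Qbar$ of orbit dimension $\rho$, a finite family $\psi = (\psi_i)$ of regular functions on $\cS$, and an absolute value $\xi$ of $\Qbar(\cS)$ extending the $p$-adic one, such that:
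\begin{enumerate}
\item[(a)] $f$ is a lift of Frobenius at $\xi$;
\item[(b)] at $\xi$, the points $\overline{a}$ and $(\overline{a},\overline{\psi})$ have transcendence degrees $\nu$ and $\dim\cS$ respectively;
\item[(c)] $\mu_{\cS}(\hh + \sum_i h \circ \psi_i) = 0$.
\end{enumerate}
\end{prop}
\begin{proof}
The family has a model $S_0$ over a subfield $K_0$ of $\Cp$ which is finitely generated over $\Qbar$. In case (4) we take $K_0 = \Qbar$. Let $z_1,\dots,z_t$ be a transcendence basis of $K_0$, and complete it to a transcendence basis $z_1,\dots,z_{t+d}$ of $K_0(S_0)$. Let $\cS$ be an affine variety over $\Qbar$ with function field $K_0(S_0)$, on which $f$ and $a$ are defined and $z : \cS \to \A^{t+d}$ is \'etale. After shrinking $S$, we have a dominant morphism $S \to \cS$. The orbit dimension is unchanged, because taking the closure of a set of rational points commutes with field extensions.

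\emph{The absolute value $\xi$.} Let $\Omega$ be an algebraic closure of the field of rational functions in $\nu$ variables over $\Cp$, with an extension of the Gauss norm. Since $e \geq \nu$, there is a point of $\Sigma(k_\Omega)$ of transcendence degree $\nu$. By lemma \ref{lemm lift}, it is equal to $\overline{a(s_1)}$ for some $s_1 \in S(\Omega)$ with $\Delta(f_{s_1}) < 1$. We view $s_1$ as a point of $\cS(\Omega)$.

Let $\Omega'$ be an algebraic closure of $\Omega(\omega_1,\dots,\omega_{t+d})$, again with an extension of the Gauss norm. For $m$ large enough, Hensel's lemma gives a point $s_2 \in \cS(\Omega')$ such that $z_i(s_2) = z_i(s_1) + p^m\omega_i$ for all $i$, and such that $f$ and $a$ have the same reductions at $s_2$ as at $s_1$. The $z_i(s_2)$ are algebraically independent over $\Cp$. Hence $s_2$ embeds the function field $\Cp(\cS)$ of $\cS \otimes_{\Qbar}\Cp$ into $\Omega'$. Let $\xi$ be the induced absolute value. It satisfies (a).

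The transcendence degree of a valued extension is at least that of its residue extension. For $\Omega'/\Cp$ the two are equal and finite, so they are equal for every subextension. The residue field of $\Cp(\cS)$ therefore has transcendence degree $t+d$, and so does that of the dense subfield $\Qbar(\cS)$.

\emph{The auxiliary functions.} For $i \leq t$ we have $z_i(s_1) \in \Cp$. Choose $\alpha_i \in \Qbar$ with $|z_i(s_1) - \alpha_i| < |p^m|$, and put $w_i = (z_i - \alpha_i)/p^m$. At $\xi$ we have $\overline{w}_i = \overline{\omega}_i$, so $\overline{w}_1,\dots,\overline{w}_t$ are algebraically independent over $\Fpbar(\overline{a})$.

Choose $x_1,\dots,x_d$ in the valuation ring of $\Qbar(\cS)$ such that $\overline{x}_1,\dots,\overline{x}_\nu$ is a transcendence basis of $\Fpbar(\overline{a})$ and $(\overline{w},\overline{x})$ is one of the whole residue field. Put $u = Tx$, where $T$ is a $d \times d$ matrix of algebraic integers all of whose minors have nonzero reduction. For every set $I$ of $d-\nu$ indices, the family $\psi = (w,(u_i)_{i \in I})$ then satisfies (b). The functions $w$ and $u$ are algebraically independent, and we shrink $\cS$ and $S$ so that $(w,u) : \cS \to \A^{t+d}$ is \'etale.

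\emph{Small points.} It remains to find $I$ for which (c) holds. In case (4) we have $t=0$, and this is theorem \ref{theo degenerate}. Assume (1).

Let $s \in S(\Cp)$ be a preperiodic parameter, and let $\Gamma_s$ be the closure of its image in $\cS$. Every point of $\Gamma_s$ is preperiodic. The map $w : \Gamma_s \to \A^t$ is dominant, so the points at which all the $w_i$ are roots of unity are dense in $\Gamma_s$. The union of the $\Gamma_s$ is dense in $\cS$. Hence the points $y \in \cS(\Qbar)$ with $\hh(y) = 0$ and $h(w_i(y)) = 0$ for all $i$ are dense in $\cS$.

Let $y$ be such a point, and let $Z$ be the component through $y$ of the fibre of $w$. It has dimension $d$. Let $H$ be ample on a compactification of $\cS$, and let $W_i = w_i^*\OO_{\PP^1}(1)$. Cutting by the equations $w_i = w_i(y)$ one at a time, and keeping each time only the component through $y$, we get
$$\bigl((a_n^*\OO(1))^j \cdot H^{d-j} \cdot \overline{Z}\bigr) \leq \bigl((a_n^*\OO(1))^j \cdot H^{d-j} \cdot W_1 \cdots W_t\bigr).$$
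The right-hand side can be computed on the generic fibre of $w$, and is $[K_0 : \Qbar(w)]$ times the corresponding number for $S$. The family therefore has rank at most $\nu$ on $Z$.

Proposition \ref{prop pointwise}, applied to $Z$, now gives a set $I$ of $d-\nu$ indices such that $y$ lies in the closure of $\{\hh + h_I + \sum_i h \circ w_i \leq \epsilon\}$ for every $\epsilon > 0$. One set $I$ occurs for a dense set of points $y$, and it satisfies (c).
\end{proof}

\section{Orbit closures}

\begin{theo}
\label{theo orbit}
Let $(\cS,f,a)$, $\psi$ and $\xi$ satisfy conditions (a), (b) and (c) of proposition \ref{prop descent}. Then $\rho \leq \nu$.
\end{theo}
\begin{proof}
Suppose that $\rho > \nu$. Let $Y$ be a component of dimension $\rho$ of the closure of $\{a_n\}$ over $\Qbar(\cS)$. Let $\mathcal{N}$ be the set of $n$ such that $a_n \in Y$, and let $\cY$ be the closure of $Y$ in $\cS \times \PP^N$. The union of the graphs of the $a_n$, for $n \in \mathcal{N}$, is dense in $\cY$. Let $K$ be a number field over which everything is defined, and let $v$ be the place given by $K \subset \Cp$.

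On $\cY$ we consider the marked point
$$b(s,y) = (y,a(s),\psi(s)),$$
where $f_s$ acts on the first two coordinates and $z \mapsto z^q$ acts on the others. We have
$$\hh_b(s,a_n(s)) = (q^n+1)\hh(s) + \sum_i h(\psi_i(s)).$$
By (c), for each $n \in \mathcal{N}$ and $\epsilon > 0$, the points of height at most $\epsilon$ are dense in the graph of $a_n$. Since $\cY$ has countably many closed subsets, there is a generic sequence $y_i = (s_i,a_{n_i}(s_i))$ in $\cY(\Qbar)$ with $\hh_b(y_i) \to 0$.

The restriction of $\xi$ to $K(\cS)$ is discrete, because its residue field has transcendence degree $\dim\cS$. The closure of $Y$ in $\PP^N$ over its valuation ring is flat, so its special fibre has dimension $\rho$. Let $\eta$ be an extension of $\xi$ to $K(\cY)$ centred at a generic point of this special fibre. The reduction $\overline{y}$ of $y$ at $\eta$ has transcendence degree $\rho$ over the residue field of $\xi$. By (b), $\overline{b}$ has transcendence degree $\rho + \dim\cS = \dim\cY$. By (a), proposition \ref{prop atom} applies to $\eta$.

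The closure of $\overline{a}$ in $\PP^N_{\Fp}$ has dimension $\nu < \rho$, so it does not contain $\overline{y}$. There is thus a form $G \in \Z[X_0,\dots,X_N]$ such that $\|G(a)\| < 1$ and $\|G(y)\| = 1$ at $\eta$. For $\theta \in (|p|,1)$ close enough to $1$, the conditions
$$\Delta(f_s) < \theta, \qquad \|G(a(s))\| < \theta, \qquad \|G(y)\| > \theta$$
define an open neighbourhood of $\eta$ in $\cY_v^{\mathrm{an}}$. By lemma \ref{lemm trap}, it contains no point of the form $(s,a_n(s))$. But every conjugate over $K$ of every $y_i$ has this form, which contradicts proposition \ref{prop atom}.
\end{proof}

\begin{proof}[Proof of theorem \ref{theo main}]
By proposition \ref{prop descent} and theorem \ref{theo orbit}, each of (1) and (4) implies $\rho \leq \nu$. The results of \cite{DM} recalled in the introduction hold over $\Cp$, which is isomorphic to $\C$ as a field. Since $\nu \leq r \leq \rho$, each of (1) and (4) implies (3), and (3) implies (2). The implication from (2) to (1) is \cite[Thm.~1.5]{DM}. Finally (1) implies (4) for a family defined over $\Qbar$, because the loci $\{a_m = a_n\}$ are then defined over $\Qbar$.
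\end{proof}

\begin{rema}
The conjecture is stated in \cite{DM} for a family of maps with base $B$ and a subvariety $\mathcal{X} \subset B \times \PP^N$ flat over $B$. To apply theorem \ref{theo main}, take $S = \mathcal{X}$ and let $a$ be the second projection. The preperiodic subvariety of dimension $\rho$ through $a$ has dense preperiodic points \cite[Thm.~5.1]{Fak}, so it is defined over the algebraic closure of the function field of $B$, as required there. If a single member of the family is a lift of Frobenius, then $e \geq \dim\mathcal{X} - \dim B$. In that case the theorem covers every $\mathcal{X}$ of minimal rank $\dim\mathcal{X} - \dim B$.
\end{rema}

\section{Two particular cases}

\begin{proof}[Proof of theorem \ref{theo curves}]
If $e \geq 1$, then theorem \ref{theo main} applies and gives $\rho = \nu \leq 1$. Otherwise $\Sigma$ is finite, and $\Fr^n$ fixes it pointwise for some $n \geq 1$. Let $s$ be one of the given parameters. The map $f_s^n$ sends the residue class of $a(s)$ to itself. On this class it strictly decreases the distance between distinct points, since
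$$\mathrm{dist}(f_s(x),f_s(x')) \leq \max\bigl(\mathrm{dist}(x,x')^{q-1},|p|,\Delta(f_s)\bigr)\,\mathrm{dist}(x,x').$$
A periodic point in this class is therefore fixed by $f_s^n$. Thus $a_n(s) = a(s)$ for infinitely many $s$, so that $a_n = a$ and $\rho = 0$.
\end{proof}

\begin{proof}[Proof of theorem \ref{theo mandel}]
The homogeneous part of degree $q$ of $g$ has no nontrivial zero. Hence $g+c$ extends to an endomorphism of $\PP^N$, and for $n \geq 1$ the map $c \mapsto a_n(c)$ extends to an endomorphism of $\PP^N$ of degree $q^{n-1}$. It follows that $\nu = \dim V$. If $\rho = \dim V$, then $r = \nu$ and the preperiodic parameters are dense.

Conversely, assume that they are dense. We have $\|g(x)\| = \|x\|^q$ when $\|x\| > 1$, so the orbit of $0$ is unbounded when $\|c\| > 1$. Thus $V$ has a point $c_0$ with integral coordinates. The map $\beta(b) = b - g(b)$ is finite and surjective. Let $S$ be a component of $\beta^{-1}(V)$ which maps onto $V$. A point of $S$ above $c_0$ is integral.

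For $b \in S$, the translation by $b$ conjugates $g + \beta(b)$ with marked point $0$ to
$$f_b(x) = g(x+b) - g(b), \qquad a(b) = -b.$$
This marked family has the same orbit dimension, and its preperiodic parameters are dense. The map $f_b$ is a lift of Frobenius whenever $b$ is integral. The reductions of the integral points of $S$ form a nonempty open subset of the special fibre of the closure of $S$ in $\PP^N$ over $\OO_{\Cp}$, and this fibre has pure dimension $\dim V$. Hence $e \geq \dim V$. Theorem \ref{theo main} gives $\rho \leq \dim V$, and equality holds because $\rho \geq \nu$ on $V$.
\end{proof}

For curves, this gives an explicit finiteness criterion. Let $g_\infty$ be the endomorphism induced by $g$ on the hyperplane at infinity $H_\infty = \{X_0 = 0\}$.

\begin{coro}
Let $g$ be as in theorem \ref{theo mandel} and let $V \subset \A^N$ be an irreducible curve. If some point at infinity $c_\infty$ of $V$ is not preperiodic for $g_\infty$, then there are only finitely many $c \in V$ such that $0$ is preperiodic for $g+c$.
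\end{coro}
\begin{proof}
Otherwise the orbit closure $Y$ over $\Cp(V)$ has dimension $1$, and $Y \cap H_\infty$ is finite. Give $\Cp(V)$ the absolute value attached to a branch of $V$ at $c_\infty$. The norm of $a_n \in \A^N$ then tends to infinity, and the reduction of $a_n$ is $g_\infty^{n-1}(c_\infty)$.

If a form $G$ vanishes on $Y \cap H_\infty$, then a power of $G$ is a multiple of $X_0$ on $Y$, so that $\|G(a_n)\| \to 0$. Apply this to integral equations of the closure of $Y \cap H_\infty$ over the valuation ring. For $n$ large enough, the reduction of $a_n$ lies in the reduction of $Y \cap H_\infty$, which is a finite set. Hence $c_\infty$ is preperiodic, a contradiction.
\end{proof}

\end{document}
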